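# Sphere Packing of Graphs via Non-Linear Potential Theory, and a Topological Obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** The least dimension in which a bounded degree graph is the contacts graph of a packing of round spheres is determined, up to a sharp logarithmic factor, by one $\ell^q$ inequality for random paths. If edges may be subdivided, a critical exponent below $d-1$ suffices for a packing in $\mathbb R^d$. This threshold is optimal, because of a topological obstruction that potential theory does not detect. We also show that the largest ball of $\mathbb Z^{d+1}$ that can be packed in $\mathbb R^d$ has radius $d^{d/2}e^{O(d)}$.

## 1. Introduction

A *sphere packing* is a family $(P_v:v\in V)$ of closed round balls with disjoint interiors. Its *contacts graph* joins $u$ and $v$ when $P_u$ and $P_v$ are tangent. We say that $G$ *packs in* $\mathbb R^d$ if it is the contacts graph of a sphere packing there, and write $\dim G$ for the least such $d\ge2$. By Koebe's theorem [Ko], a finite graph packs in $\mathbb R^2$ exactly when it is planar.

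What replaces planarity when $d>2$? This is the question behind the work of Benjamini and Schramm [BS], and it is posed for round spheres by Benjamini and Curien [BC, Question 1].

Many necessary conditions are known. They involve separators [MTTV], eigenvalues [ST], $d$-harmonic functions and $\ell^d$-cohomology [BS, P], and conformal growth [L2]. Poincaré profiles [HM] give related obstructions. The existence results we know of concern special families [Ch], or let the dimension grow with the number of vertices [FM], or replace spheres by other objects [KL, DGLTU]. Recognition is NP-hard already in $\mathbb R^3$ (see [HK]), so an approximate answer is the natural goal.

Let $1<p<\infty$ and $q=p/(p-1)$. Define the *$p$-spread* of $G$ by
$$\sigma_p(G)=\inf_\gamma\Big(\sum_{v\in V}\mathbb P(v\in\gamma)^q\Big)^{1/q}.$$
The infimum is over random paths $\gamma$, taking finitely many values, whose two endpoints are independent and identically distributed. This is a hereditary form of the flow energy of Biswal, Lee and Rao [BLR], and by duality of Lee's extremal spread [L1]. It is at most $1$ and is nondecreasing in $p$. Put
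$$s(G)=\inf\{p\ge2:\sigma_p(G)\ge 1/48\},\qquad p(G)=\inf\{p>1:\sigma_p(G)>0\}.$$

**Theorem 1.** *Let $G$ be a connected graph, finite or infinite, with degrees at most $\Delta$.*

*(a) If $G$ packs in $\mathbb R^d$, $d\ge 2$, then $\sigma_d(G)\ge1/48$.*

*(b) If $\sigma_p(G)\ge\sigma>0$ for some $p\ge2$, then $G$ packs in dimension at most $C(\Delta)\,p\log(p/\sigma)$, with tangent spheres having radii within a factor $2$.*

*Hence*
$$s(G)\le\dim G\le C(\Delta)\,s(G)\log s(G).$$
*The logarithm cannot be removed, even for cubic graphs.*

Thus a bounded degree graph packs in some Euclidean space if and only if $p(G)<\infty$.

**Corollary 2.** *Among graphs of bounded degree:*

*(a) Every graph of polynomial growth, and every Cayley graph of a hyperbolic group, packs in some $\mathbb R^d$.*

*(b) A graph with no $K_h$ minor packs in dimension $C(\Delta)\log h$.*

*(c) If $G$ maps regularly to $G'$ and $\dim G'<\infty$, then $\dim G<\infty$. In particular, packing in some dimension is a rough isometry invariant.*

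Part (a) answers Problem 1 of [BS]. Problem 4 there fixes the dimension, but allows the graph to change by a rough isometry. In that setting we have the following.

**Theorem 3.** *Let $d\ge3$ and let $G$ have bounded degree. If $p(G)<d-1$, then a subdivision of $G$, with boundedly many vertices on each edge, packs in $\mathbb R^d$. If $p(G)>d$, then no bounded degree graph roughly isometric to $G$ does.*

One might expect $p(G)<d$ to be enough. The next theorem shows why it is not.

**Theorem 4.** *Let $G$ be a locally finite Gromov hyperbolic graph that packs in $\mathbb R^d$, $d\ge 2$. Then some subset of $\partial G$ of Hausdorff dimension $0$ meets every compact subset of $\partial G$ of topological dimension at least $d-1$.*

**Corollary 5.** *Let $d\ge3$. In each of the following cases, no locally finite graph roughly isometric to $G$ packs in $\mathbb R^d$.*

*(a) $G$ is a suitable bounded degree graph with $p(G)\le d-1+\varepsilon$, where $\varepsilon>0$ is arbitrary.*

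*(b) $G$ is a Cayley graph of the fundamental group of a compact hyperbolic $(d+1)$-manifold with nonempty totally geodesic boundary. Here $p(G)<d$.*

So $d-1$ is the best constant in Theorem 3. Closed hyperbolic $(d+1)$-manifolds were excluded in [BS] by the absence of non-constant $d$-Dirichlet $d$-harmonic functions. The groups in (b) do carry such functions.

Finally, we answer Problem 3 of [BS].

**Theorem 6.** *Let $R(d)$ be the largest radius of a ball in $\mathbb Z^{d+1}$ that packs in $\mathbb R^d$. There is an absolute constant $C$ such that $C^{-d}d^{d/2}\le R(d)\le C^dd^{d/2}$ for all large $d$.*

**Remarks:**

1) The closest relative of Theorem 1(b) is the theorem of Krauthgamer and Lee [KL]: a graph of growth rate $\rho$ is a subgraph of the $\ell^\infty$ lattice of dimension $O(\rho\log\rho)$. There all cells have the same size. Here the sizes must be found first, and tangencies must be exact.

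2) Lee [L2] derives metrics of polynomial growth from a packing. We derive such a metric from the spread (Section 4), and then a packing from the metric (Sections 5 and 6). The proof of Theorem 4, in Section 7, is independent of these sections.

## 2. Notations and Terminology

Graphs are connected and locally finite, with at least one edge. A single vertex counts as a path. Constants written $C$ are absolute unless a dependence is indicated.

A *metric* on $G=(V,E)$ is a function $m:V\to[0,\infty)$. The $m$-length of a path is the sum of $m$ over its vertices, and $d_m(x,y)$ is the infimum of the $m$-lengths of paths from $x$ to $y$. The triangle inequality holds, but $d_m(x,x)=m(x)$. The $d_m$-diameter of $S$ is the supremum of $d_m$ on $S\times S$. Note that $d_m(x,y)$ is concave in $m$.

For a random path write $c(v)=\mathbb P(v\in\gamma)$. Its expected $m$-length is $\sum m c\le\|m\|_p\|c\|_q$. By the minimax theorem, every probability measure $\mu$ on a finite connected subgraph $H$ of $G$ satisfies
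$$\max_{\|m\|_p\le1}\sum_{x,y}\mu(x)\mu(y)\,d_m(x,y)\ \ge\ \sigma_p(H)\ \ge\ \sigma_p(G),\tag{1}$$
where distances are taken in $H$.

A map between bounded degree graphs is *regular* if it is Lipschitz and its fibers have bounded size. Rough isometries are regular. Push a random path forward by a regular map $G\to G'$, replacing each edge by a geodesic. This increases $\|c\|_q$ by at most a constant factor, so
$$p(G)\le p(G').\tag{2}$$

For a compact set $Z\subset(0,1)^d$, let $G(Z)$ be the graph whose vertices are the closed dyadic subcubes of $[0,1]^d$ that meet $Z$. A cube is joined to its parent and to the cubes of its own size that it touches. This graph has bounded degree and is hyperbolic, and its boundary is bi-Hölder equivalent to $Z$; see [BP]. If the boundary of a hyperbolic group is quasisymmetric to $Z$, then its Cayley graphs are roughly isometric to $G(Z)$. Every non-elementary hyperbolic group arises in this way [BoS].

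## 3. Lower bounds for the spread

**Proof of Theorem 1(a):** Let $P_v$ have center $z_v$ and radius $r_v$. Let $\gamma$ be a random path whose endpoints are independent with law $\mu$. If $\mu$ has an atom larger than $1/2$, then $\|c\|_q>1/2$.

Otherwise let $B(z,R)$ be a smallest closed ball containing centers of total mass more than $1/2$. Then $R>0$, and every ball of radius $R/2$ has mass at most $1/2$. So with probability at least $1/4$, the first center of $\gamma$ lies in $B(z,R)$ and the last is farther than $R/2$ from it.

Put $m(v)=\min(2r_v,R)/R$ if $P_v$ meets $B(z,2R)$, and $m(v)=0$ otherwise. The balls along $\gamma$ have connected union, so on the above event $\gamma$ has $m$-length at least $1/2$. Hence $\sum mc\ge1/8$.

Each $P_v$ with $m(v)>0$ contains a ball of radius $m(v)R/2$ inside $B(z,3R)$. Comparing volumes gives $\|m\|_d\le6$, and so $\|c\|_q\ge1/48$. $\square$

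The same argument gives the next two estimates.

**Lemma 7.** *(a) With balls taken in the graph distance,*
$$\sigma_p(G)\ge\tfrac14\inf_{z\in V,\ R\ge1}R\,|B(z,2R)|^{-1/p}.$$

*(b) Suppose that, for all $n$, each dyadic cube contains $O(2^{nt})$ vertices of $G(Z)$ lying $n$ generations below it, uniformly in the cube. Then $\sigma_p(G(Z))>0$ for all $p>\max(t,1)$.*

**Proof:** (a) Again we may assume that no atom of $\mu$ exceeds $1/2$. Let $R\ge1$ be the least integer for which some $B(z,R)$ has mass more than $1/2$. With probability at least $1/4$, the path starts in $B(z,R)$ and ends at distance at least $R$ from its start. It then has at least $R$ vertices in $B(z,2R)$. Take $m$ to be the indicator of this ball.

(b) For a vertex $D$, let $N(D)$ be the set of vertices contained in the concentric cube $3D$ and no larger than $D$. Choose $D$ of smallest side $\ell$ with $\mu(N(D))>1/2$. For vertices in $5D$ of side at most $\ell$, let $m$ be the side divided by $\ell$, and let $m=0$ elsewhere. Since $p>t$, the norm $\|m\|_p$ is bounded independently of $\mu$.

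Suppose the path starts at $x\in N(D)$. If $x$ has side $\ell$, then $m(x)=1$. Otherwise let $D'\supset x$ be the dyadic cube of side $\ell/2$. With probability at least $1/2$ the path leaves $N(D')$, and leaving costs $m$-length at least $1/2$. Thus $\sum mc\ge1/8$. $\square$

We will also use the inequality of Spielman and Teng, with its dependence on $d$. Suppose $G$ has $n\ge5$ vertices, has degrees at most $\Delta$, and packs in $\mathbb R^d$. By [ST], the packing can be moved to the unit sphere $S^d$ so that the centers $z_v\in S^d$ of the caps sum to zero. A cap of angular radius $\rho_v$ has relative volume at least $(\rho_v/\pi)^d$, so $\sum\rho_v^d\le\pi^d$. The first nonzero eigenvalue of the Laplacian therefore satisfies
$$\lambda_1(G)\le\frac1n\sum_{uv\in E}|z_u-z_v|^2\le\frac{2\Delta}n\sum_v\rho_v^2\le2\pi^2\Delta\,n^{-2/d}.\tag{3}$$

## 4. A uniformizing metric

In this section $p>1$ and $\sigma_p(G)\ge\sigma>0$. We look for a metric whose own volume grows polynomially. In Lemmas 8 and 9 the graph is finite, and $\mu$ is an arbitrary finite measure on $V$.

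**Lemma 8.** *There is a metric $m$ with $\|m\|_p\le16/\sigma$ such that every set of $d_m$-diameter at most $1$ has mass at most $\frac{31}{32}\mu(V)$.*

**Proof:** Normalize $\mu(V)=1$. We claim that some $m$ with $\|m\|_p\le1/\sigma$ satisfies
$$\sum_{x,y}\mu(x)\mu(y)\min(d_m(x,y),1)\ge1/8.$$
Suppose not. Since $\min(t,1)=\min_{0\le a\le1}(at+1-a)$, the minimax theorem gives $a:V^2\to[0,1]$ such that, for all these $m$,
$$\sum_{x,y}\mu(x)\mu(y)\big(a(x,y)d_m(x,y)+1-a(x,y)\big)<1/8.$$
Taking $m=0$ shows that $T=\{x:\sum_y\mu(y)a(x,y)\ge3/4\}$ has mass at least $1/2$.

Put $h(x)=\sum_y\mu(y)a(x,y)d_m(x,y)$. For $x,x'\in T$ we have $\sum_y\mu(y)a(x,y)a(x',y)\ge1/2$, so the triangle inequality gives $d_m(x,x')\le2h(x)+2h(x')$. The mean distance under $\mu(\cdot\mid T)$ is thus at most $8\sum\mu h<1$, for every such $m$. This contradicts (1) and proves the claim.

For the metric of the claim, a set $S$ of $d_m$-diameter at most $1/16$ satisfies $1/8\le1-\mu(S)^2+1/16$. Hence $\mu(S)\le31/32$, and $16m$ is as required. $\square$

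The next lemma is an inequality of Korevaar type [Kor, KLPT]. Its cost must be linear in the total mass.

**Lemma 9.** *Let $M_0=(112p/\sigma)^{12p}$. There is a metric $m$ with $\|m\|_p^p\le\mu(V)$ such that every set of $d_m$-diameter at most $1$ has mass at most $M_0$.*

**Proof:** Put $M_n=M_0(32/31)^n$, and define $a_n$ by $a_0=0$ and
$$1+a_{n+1}=(1+a_n)\big(1+(\log M_n)^{-2}\big).$$
Since $\log M_0>56$, we have $\sum(\log M_n)^{-2}<0.6$, and so $a_n<1$. We prove the lemma for $\mu(V)\le M_n$, with the bound $\|m\|_p^p\le a_n\mu(V)$, by induction on $n$. For $n=0$ take $m=0$.

Let $M=\mu(V)\in(M_n,M_{n+1}]$ and $\eta=(\log M)^{-2}$. Let $m_0$ be $7(\log M)^3$ times the metric of Lemma 8. Using $\log M\le10pM^{1/(10p)}$ and $M\ge M_0$, we get
$$\|m_0\|_p^p\le(112/\sigma)^p(\log M)^{3p}\le\eta M.$$

Let $\mathcal F$ be the family of sets of $d_{m_0}$-diameter at most $1$ and mass at least $1$. We cover $\mathcal F$ by the procedure of Awerbuch and Peleg [AP]. Pick $Y_0\in\mathcal F$, and let $Y_{i+1}$ be the union of the members of $\mathcal F$ that meet $Y_i$. Stop at the first $i$ with $\mu(Y_{i+1})\le(1+\eta)\mu(Y_i)$. Output $Y_{i+1}$, delete from $\mathcal F$ all members that meet $Y_i$, and repeat until $\mathcal F$ is empty.

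The sets $Y_i$ at which different rounds stop are disjoint. So the outputs $U_1,U_2,\dots$ have total mass at most $(1+\eta)M$. Every member of the original family lies in some $U_j$. In each round $(1+\eta)^i\le M$, so $U_j$ has $d_{m_0}$-diameter at most $2i+3\le7(\log M)^3$. Hence $\mu(U_j)\le\frac{31}{32}M\le M_n$.

Apply the induction hypothesis to the restriction of $\mu$ to $U_j$, obtaining a metric $m_j$ on $V$. Put $m=\max_{j\ge0}m_j$. Then
$$\|m\|_p^p\le\eta M+a_n(1+\eta)M\le a_{n+1}M.$$
A set of $d_m$-diameter at most $1$ and mass greater than $M_0$ would lie in some $U_j$, contrary to the choice of $m_j$. $\square$

So far the measure was given in advance. We need it to be the volume of the metric being constructed, and a fixed point argument achieves this.

For $w:V\to(0,\infty)$, give the edge $e=uv$ the length $w(e)=\max(w(u),w(v))$. Let $\rho$ be the resulting path distance and let $B(x,R)$ denote its closed balls. For $x\ne y$ we have $w(x),w(y)\le\rho(x,y)$ and $d_w(x,y)\le2\rho(x,y)$.

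**Proposition 10.** *Let $G$ be finite or infinite, with degrees at most $\Delta$, and let $Q>p$. There are $w:V\to(0,1]$ with $\|w\|_p\le1$ and $C_0=C_0(p,Q,\sigma)\ge 1$ such that $w(u)\le3\Delta w(v)$ for adjacent $u,v$, and*
$$\sum_{y\in B(x,R)}w(y)^Q\le C_0R^Q\qquad\text{whenever }R\ge w(x).\tag{4}$$
*If $p\ge2$ and $Q=2p$, then $\log C_0\le Cp\log(p/\sigma)$.*

**Proof:** Summing two geometric series gives $b=b(p,Q)\ge1$ such that
$$\sum_{j\in\mathbb Z}2^{jp}\min(t/2^j,1)^Q\le(bt)^p\qquad(t>0).$$
For $Q=2p$ we may take $b=4$. Fix $r_0>0$ on $V$ with $\|r_0\|_p\le1/3$.

First let $G$ be finite, and put $\mathcal K=\{r\ge r_0:\|r\|_p\le1\}$. For $r\in\mathcal K$, let $\Gamma(r)$ be the set of $r'\in\mathcal K$ such that $r(u)\le3\Delta r'(v)$ for adjacent $u,v$, and
$$\sum_y\min(r(y),R)^Q\Big(1-\frac{d_{r'}(x,y)}R\Big)_+\le M_0(12bR)^Q\qquad(x\in V,\ R>0).\tag{5}$$
The left side is continuous in $(r,r')$ and convex in $r'$. So $\Gamma$ has closed graph and convex values.

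To see that $\Gamma(r)$ is nonempty, apply Lemma 9 to each measure $\mu_j=\min(r/2^j,1)^Q$, obtaining $m_j$. Then $m=\sup_j2^jm_j$ satisfies
$$\|m\|_p^p\le\sum_j2^{jp}\mu_j(V)\le b^p.$$
Put
$$r'(v)=r_0(v)+\frac{m(v)}{3b}+\frac1{3\Delta}\max_{u\sim v}r(u).$$
Each term has norm at most $1/3$, so $r'\in\mathcal K$. Given $x$ and $R$, choose $j$ with $6bR\le2^j<12bR$. The set $\{y:d_{r'}(x,y)<R\}$ has $d_{m_j}$-diameter at most $1$, so its $\mu_j$-mass is at most $M_0$. This gives (5). By Kakutani's theorem there is $w\in\Gamma(w)$.

In general, exhaust $G$ by finite connected induced subgraphs, and let $w_n$ be the fixed points just found. Since $r_0\le w_n\le1$, a subsequence converges pointwise to a positive $w$. It inherits the bounds on the norm and on adjacent vertices.

Let $R\ge w(x)$ and let $S\subset B(x,R)$ be finite. On $S$ we have $w\le R$, and $d_{w_n}(x,\cdot)\le3R$ for large $n$. Apply (5) with radius $6R$ and pass to the limit. This gives (4) with $C_0=2M_0(72b)^Q$. $\square$

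## 5. From the metric to points in $\mathbb R^k$

**Proposition 11.** *Let $w$ be as in Proposition 10. Let $0<\alpha<1$, let $k$ be an integer with $\alpha k>Q$, and put $r=w^\alpha$. There are $f:V\to\mathbb R^k$ and $K<\infty$ such that:*

*(i) $|f(u)-f(v)|\le\max(r(u),r(v))$ for adjacent $u,v$.*

*(ii) For every $t>0$, each ball of radius $t$ contains $f(v)$ for at most $K$ vertices with $t\le r(v)\le2t$.*

*If $\alpha\le1/2$ and $\alpha k\ge2Q$, then $\log K\le C\big(\log C_0+k\log(k+\log C_0)\big)$.*

The distance $\rho$ need not be doubling. We compensate by letting our functions be steeper on short edges. Put
$$\beta=\frac{1+\alpha}2,\qquad \Lambda=4\log C_0+\frac{8Q}{1-\beta}.$$

**Lemma 12.** *Let $R>0$ and $0<\eta<1$. There are a random partition of $V$ and a random function $\psi:V\to[0,1]$ with the following properties.*

*(a) In each cell, the sum of $w^Q$ over the vertices with $w\le R$ is at most $C_0R^Q$.*

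*(b) $\mathbb P(\psi(x)<1)\le\eta$ for every $x$.*

*(c) If $\xi:V\to[0,1]$ is constant on cells, then $\psi\xi$ changes by at most $(\Lambda/\eta)(w(e)/R)^\beta$ along each edge $e$.*

**Proof:** We use the partition of [CKR], in the weighted form of [KLMN]. Let $\nu=w^Q$, a finite measure. Order the vertices by independent exponential clocks with rates $\nu(y)$, and choose $t$ uniformly in $[R/2,R]$. Assign each $x$ to the first vertex of $B(x,t)$. Each cell lies in a ball $B(y,R)$, and this ball is $\{y\}$ if $w(y)>R$. So (a) follows from (4).

Let $\delta\le R/4$. The ball $B(x,\delta)$ lies in one cell if the first vertex of $B(x,t+\delta)$ belongs to $B(x,t-\delta)$. The probability that this fails is at most
$$\mathbb E\log\frac{\nu B(x,t+\delta)}{\nu B(x,t-\delta)}\le\frac{4\delta}R\log\frac{\nu B(x,5R/4)}{\nu B(x,R/4)}.\tag{6}$$

Let $\rho'$ be the path distance with edge lengths $(w(e)/R)^\beta$, and put $\kappa=\eta/\Lambda\le1/4$. Let $\psi(x)$ be the $\rho'$-distance from $x$ to the complement of its cell, divided by $\kappa$ and truncated at $1$. Then (c) holds.

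If $w(x)>R$, then $\psi(x)=1$. Otherwise put $a=\nu B(x,R/4)/R^Q$. A path from $x$ of $\rho'$-length at most $\kappa$ stays in $B(x,R/4)$, so each of its edges has $w(e)\le\min(a,1)^{1/Q}R$. Its $\rho$-length is therefore at most $\delta=\kappa R\min(a,1)^{(1-\beta)/Q}$. By (4) and (6),
$$\mathbb P(\psi(x)<1)\le4\kappa\min(a,1)^{(1-\beta)/Q}\log(2^QC_0/a)\le\kappa\Lambda=\eta.\qquad\square$$

**Proof of Proposition 11:** We add random displacements one scale at a time, from large to small. The local lemma is used at each scale, as in [KL], but it is applied to the mass sent to each cube.

Choose $\lambda\ge2$ with
$$\lambda^{\beta/\alpha-1}\ge10k,\qquad\lambda^{k-Q/\alpha}\ge(200k)^k.\tag{7}$$
If $\alpha\le1/2$ and $\alpha k\ge2Q$, take $\lambda=(200k)^2$. Put
$$L=2\Lambda\lambda^2,\qquad A=C_0(20\lambda)^{3k},\qquad R_j=\lambda^{-j/\alpha},\qquad V_j=\{v:w(v)\le R_j\}.$$
We construct bounded maps $F_j:V_j\to\mathbb R^k$ with two properties.

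(A$_j$) $|F_j(u)-F_j(v)|_\infty\le L(w(e)/R_j)^\beta$ for every edge $e=uv$ in $V_j$.

(B$_j$) If each $v\in V_j$ is given the mass $(w(v)/R_j)^Q$, then $F_j$ sends mass at most $A$ to each half-open unit cube of the integer grid.

Start with $F_0=0$, and suppose $F_j$ is given. Let $(\varphi_a)_{a\in\mathbb Z^k}$ be the barycentric coordinates of the standard (Freudenthal) triangulation of $\mathbb R^k$. They sum to $1$. At a point of a unit cube at most $k+1$ of them are nonzero, and these belong to corners of that cube. Also
$$\sum_a|\varphi_a(y)-\varphi_a(y')|\le4k|y-y'|_\infty.$$

For each $a\in\mathbb Z^k$ and each coordinate $i$, take an independent partition and function $\psi_{a,i}$ from Lemma 12, with $R=R_{j+1}$ and $\eta=1/\lambda$. Give the cells independent uniform labels in $[0,1]$, and let $\xi_{a,i}(v)$ be the label of the cell of $v$. For $v\in V_{j+1}$ define
$$F_{j+1}(v)_i=\lambda\Big(F_j(v)_i+\sum_a\varphi_a(F_j(v))\,\psi_{a,i}(v)\,\xi_{a,i}(v)\Big).$$

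*Property (A$_{j+1}$).* Along an edge $e$ in $V_{j+1}$, each coordinate changes by at most
$$\big(5kL\lambda^{1-\beta/\alpha}+\Lambda\lambda^2\big)(w(e)/R_{j+1})^\beta\le L(w(e)/R_{j+1})^\beta.$$
This holds for every outcome.

*Property (B$_{j+1}$).* For now keep the masses of stage $j$. Fix a unit cube $D$, and let $W$ be the set of $v\in V_{j+1}$ with $F_j(v)\in D$. For $v\in W$ choose $a$ with $\varphi_a(F_j(v))\ge1/(k+1)$. Conditionally on the partitions, the coordinates of $F_{j+1}(v)$ are independent. So this point falls in any given unit cube with conditional probability at most
$$\pi(v)=\prod_{i=1}^k\Big(\frac{k+1}\lambda+\mathbf 1\{\psi_{a,i}(v)<1\}\Big).$$
We have $\mathbb E\pi(v)\le\theta:=((k+2)/\lambda)^k$. By Markov's inequality, the sum of $\pi(v)$ over $W$, weighted by mass, is at most $6\cdot3^k\theta A$, except with probability $3^{-k}/6$.

Each vertex uses at most $k(k+1)$ labels. By Lemma 12(a), the vertices using any one label have mass at most $C_0$. So the mass that $W$ sends to a given unit cube has conditional variance at most $k(k+1)C_0A$. At most $(3\lambda)^k$ cubes can be reached from $D$. By Chebyshev's inequality, the probability that one of them exceeds its conditional mean by $\theta A$ is at most
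$$\frac{(3\lambda)^kk(k+1)C_0}{\theta^2A}\le\frac{3^{-k}}6.$$

Call $D$ *bad* if $W$ sends mass more than $7\cdot3^k\theta A$ to some unit cube. We have shown that this has probability at most $3^{-k-1}$. The event depends only on variables attached to the corners of $D$. It is thus independent of the family of all the other such events except $3^k-1$ of them. Only finitely many cubes are occupied, so by the Lovász local lemma there is an outcome with no bad cube. Fix one.

Each unit cube then receives mass from at most $3^k$ cubes $D$. Passing to the masses of stage $j+1$ multiplies by $\lambda^{Q/\alpha}$. By (7), the total in each cube is at most
$$7\cdot9^k(k+2)^k\lambda^{Q/\alpha-k}A\le A.$$
This completes the induction.

Let $j(v)$ be the last $j$ with $v\in V_j$, so that $\lambda^{-j(v)-1}<r(v)\le\lambda^{-j(v)}$. Put $F(v)=\lambda^{-j(v)}F_{j(v)}(v)$. For $j\le j(v)$ we have $|F(v)-\lambda^{-j}F_j(v)|_\infty\le2\lambda^{-j}$. If $uv$ is an edge with $w(u)\ge w(v)$, then (A$_{j(u)}$) gives
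$$|F(u)-F(v)|_\infty\le(L+2)\lambda\,r(u).$$
So $f=F/(\sqrt k(L+2)\lambda)$ satisfies (i).

By (B$_j$), a grid cube of side $\lambda^{-j}$ contains $F(v)$ for at most $A\lambda^{Q/\alpha}\le A\lambda^k$ vertices with $j(v)=j$. The condition $t\le r(v)\le2t$ allows at most two values of $j(v)$, both with $\lambda^{-j(v)}\ge t$. So (ii) holds with $K=2(CkL\lambda)^kA\lambda^k$. This also gives the stated bound on $\log K$. $\square$

## 6. Sphere packing in $\mathbb R^d$

It remains to create the tangencies. For Theorem 1 we use nearly orthogonal vectors, in the spirit of Frankl and Maehara [FM].

**Proof of Theorem 1(b):** Assume $\Delta\ge2$ and put $\delta=1/(2\Delta)$. Define $\alpha<1/2$ by $(3\Delta)^\alpha=1+\delta$. Apply Propositions 10 and 11 with $Q=2p$ and $k=\lceil4p/\alpha\rceil$, and write $r_v=r(v)$. Adjacent vertices have $r_u\le(1+\delta)r_v$. After multiplying $f$ by $\sqrt\delta/2$, they also have $|f(u)-f(v)|^2\le\delta r_ur_v$.

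Call distinct vertices $u,v$ *near* if $1/10\le r_u/r_v\le10$ and $|f(u)-f(v)|\le r_u+r_v$. By (ii), each vertex is near at most $K'=C(\Delta)^kK$ others, and
$$\log K'\le C(\Delta)\,p\log(p/\sigma).$$

For an edge $e=uv$ define
$$t_e=\frac{(2+\delta)(r_u^2+r_v^2)-(r_u+r_v)^2+|f(u)-f(v)|^2}{2r_ur_v}.$$
The numerator equals $\delta(r_u^2+r_v^2)+(r_u-r_v)^2+|f(u)-f(v)|^2$, so $0<t_e\le3\delta$. For a vertex put $t_v=2+\delta-\sum_{e\ni v}t_e$, which is positive.

Let $S(v)$ consist of $v$ and the edges at $v$. We make two greedy choices on $V\cup E$.

- A coloring $\chi$ with $O(\Delta^2)$ colors, injective on $S(u)\cup S(v)$ for every edge $uv$.
- Unit vectors $\zeta_x$ such that $|\langle\zeta_x,\zeta_{x'}\rangle|\le\delta/4$ whenever $x\in S(u)$ and $x'\in S(v)$ are distinct and $u,v$ are near.

The second choice needs a supply of $O(\Delta K')$ unit vectors with pairwise inner products at most $\delta/4$ in absolute value. Random sign vectors provide it in dimension $O(\delta^{-2}\log(\Delta K'))$.

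With $\mathbf e_1,\mathbf e_2,\dots$ orthonormal, put
$$y_v=r_v\sum_{x\in S(v)}\sqrt{t_x}\;\mathbf e_{\chi(x)}\otimes\zeta_x,$$
so that $|y_v|^2=(2+\delta)r_v^2$. Let $P_v$ be the ball with center $(f(v),y_v)$ and radius $r_v$. There are four cases for distinct $u,v$.

- If $e=uv$ is an edge, then $\langle y_u,y_v\rangle=t_er_ur_v$. By the definition of $t_e$, the centers are at distance exactly $r_u+r_v$.
- If $u,v$ are near but not adjacent, Cauchy–Schwarz gives $|\langle y_u,y_v\rangle|\le\frac\delta4|y_u||y_v|\le\frac{3\delta}4r_ur_v$. Hence $|y_u-y_v|^2\ge(r_u+r_v)^2+\frac\delta2r_ur_v$.
- If $r_u>10r_v$, then $|y_u-y_v|\ge\sqrt2(r_u-r_v)>r_u+r_v$. The same holds with $u$ and $v$ exchanged.
- In the remaining case $|f(u)-f(v)|>r_u+r_v$.

So $(P_v)$ is a packing with contacts graph $G$, in dimension at most $C(\Delta)p\log(p/\sigma)$. $\square$

**Sharpness in Theorem 1:** Let $G$ be a cubic graph on $n$ vertices, and let $p\ge2$ satisfy $p^p\ge n$. We have $|B(z,2R)|\le\min(3\cdot4^R,n)$. Use the first bound for $R\le p$ and the second for $R>p$. Lemma 7(a) then gives $\sigma_p(G)\ge1/28$. Hence $s(G)=O(\log n/\log\log n)$. For expanders, (3) shows that $\dim G$ is at least a constant times $\log n$. $\square$

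**Proof of Corollary 2:** Parts (a) and (c) follow from Theorem 1, Lemma 7 and (2).

For (b) we may take $h\ge3$, and it suffices to show that $\sigma_2(G)\ge h^{-2}$. The argument is a version of that in [BLR]. Suppose a random path has $\sum c(v)^2<h^{-4}$. Sample points $x_i$ and $y_{ij}=y_{ji}$, for distinct $i,j\le h$, independently from its endpoint law. Given these points, sample paths $\gamma_{ij}$ from $x_i$ to $y_{ij}$ independently from the conditional laws.

Two of these paths with no endpoint variable in common are independent, so they meet with probability less than $h^{-4}$. With positive probability no such pair meets. For $i>j$, stop $\gamma_{ij}$ just before it first hits $\gamma_{ji}$. It does not start on $\gamma_{ji}$, because $x_i$ lies on a path disjoint from $\gamma_{ji}$. The sets $\bigcup_j\gamma_{ij}$ then form a $K_h$ minor. $\square$

**Proof of Theorem 3:** The second statement follows from Theorem 1(a) and (2).

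For the first, choose $p(G)<p<Q<\alpha(d-1)$ with $\alpha<1$, and apply Proposition 11 with $k=d-1$. Tile the upper half-space by the cubes $D\times[\ell,2\ell]$, where $D$ is a dyadic cube of side $\ell$ in $\mathbb R^{d-1}$. Assign $v$ to a tile containing $(f(v),r(v))$. By (ii), each tile receives boundedly many vertices.

Adjacent vertices have comparable values of $r$. So by (i), each edge can be routed along a chain of boundedly many distinct tiles, in which consecutive tiles share a $(d-1)$-dimensional face. Each tile is then used by boundedly many edges.

Whenever a route crosses a face, give it its own small ball centered in the relative interior of that face. Take these balls from a fixed finite list of disjoint positions, scaled to the face. Inside each tile, place one further ball for each of its vertices.

In each tile, prescribed pairs of balls must now be joined. Since $d\ge3$, this can be done by disjoint smooth arcs in the open tile, which avoid the other balls and meet their end spheres orthogonally. Replace each arc by a string of small balls, tangent to the two end spheres, in which only consecutive balls touch.

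Up to similarity, only finitely many patterns occur in a tile. Fixing one solution for each pattern bounds the number of balls on an edge. $\square$

## 7. Lack of packing via topology

We use three classical facts about topological dimension. The first is the countable sum theorem for closed sets. The second is Hurewicz's theorem that a finite-to-one continuous map of a compact metric space does not lower dimension. Both are in [HW]. The third is due to Alexandroff.

(∗) *If a compact set $S\subset S^d$ has dimension $d-1$, then every basis of small open balls contains a ball $B$ such that $B\setminus S$ is disconnected.*

Indeed, the dimension of $S$ equals its cohomological dimension [Dr], so $H^{d-1}_c(S\cap U)\ne0$ for some open $U$. By the Mayer–Vietoris sequence in top degree, $U$ may be taken from the basis. Alexander duality then gives (∗).

The idea of the proof is as follows. The balls and their points of tangency form a connected set, which reaches every limit point without crossing the limit set. This leaves no room for many disjoint walls in the limit set.

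**Proof of Theorem 4:** Transfer the packing to $S^d$, where the radii satisfy $\sum r_v^d<\infty$. Fix a root $o$, and let $|v|$ be the distance from it. A *ray* is a geodesic ray $\gamma=(\gamma_0,\gamma_1,\dots)$ from $o$. In a visual metric, the endpoints of the rays through $v$ form a set of diameter $O(e^{-a|v|})$, for some $a>0$.

*Step 1: discarding slow rays.* For $\varepsilon>0$, call $v$ *large* if $r_v>e^{-\varepsilon|v|}$. The sum of $e^{-\varepsilon d|v|}$ over large vertices is finite. So the endpoints of rays with infinitely many large vertices form a set $\Xi_\varepsilon$ of Hausdorff dimension at most $\varepsilon d/a$. The set $\Xi=\bigcap_i\Xi_{1/i}$ has dimension $0$.

Fix $\varepsilon=1/i$ and an integer $n_0$. Let $\mathcal R$ be the compact space of rays with $r_{\gamma_n}\le e^{-\varepsilon n}$ for all $n\ge n_0$, and let $Z\subset\partial G$ be the compact set of their endpoints. These countably many sets $Z$ cover $\partial G\setminus\Xi$. By the sum theorem, it suffices to find in each $Z$ a countable set that meets all compact subsets of $Z$ of dimension at least $d-1$. Constants may now depend on $d$, $\varepsilon$ and $n_0$.

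Along $\gamma\in\mathcal R$ the balls converge to a point $F(\gamma)$, and $P_{\gamma_n}$ lies within $Ce^{-\varepsilon n}$ of it. Two rays with the same endpoint stay at bounded distance in $G$, and $r_v\to0$ at infinity. So $F$ induces a continuous map $F:Z\to S^d$. Put $Y=F(Z)$.

*Step 2: many scales contain a ball of the ray.* Let $\gamma\in\mathcal R$ and $y=F(\gamma)$, and fix any tail of $\gamma$. Let $A_j$ be the closed annulus around $y$ with radii $2^{-j-1}$ and $2^{-j}$. Call $j$ *good* if a ball of the tail with radius at least $c2^{-j}$ meets $A_j$. Here $c<1/2$ is a constant to be chosen.

The tail crosses $A_j$ for all large $j$. If such a $j$ is not good, then at least $1/(4c)$ balls of the tail meet $A_j$. Each ball is counted in this way for at most two values of $j$. On the other hand, at most $C_1J$ balls of $\gamma$ meet $A_1\cup\dots\cup A_J$, for a constant $C_1\ge 1$. Taking $c=1/(16C_1)$, we find that the good $j$ have lower density at least $1/2$.

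This has two consequences. First, *$F$ is finite-to-one on $Z$.* Suppose $N$ distinct points map to $y$, and choose pairwise disjoint tails of rays to them. Some $j$ is good for at least $N/3$ of these tails. Then $B(y,3\cdot2^{-j})$ contains $N/3$ balls of radius $c2^{-j}$ with disjoint interiors, which bounds $N$.

Second, *$Y$ contains no point of tangency.* If $P_u$ and $P_v$ are tangent at $y$, the part of $B(y,t)$ outside them has volume $o(t^d)$. So a tail that avoids $u$ and $v$ could have only finitely many good $j$.

Clearly $Y$ also misses the interiors of the balls. It follows that $Y$ has empty interior. For $\gamma\in\mathcal R$, let $T(\gamma,n)$ be the union of the open balls of $\gamma_n,\gamma_{n+1},\dots$ and their consecutive points of tangency. This set is connected, is disjoint from $Y$, and has $F(\gamma)$ in its closure.

*Step 3: crossing $Y$ in finitely many points.* Let $B$ be a small open ball and let $x,x'\in B$. We claim that some connected subset of $B$ contains $x$ and $x'$ and meets $Y$ in a finite set $J(B,x,x')$.

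Let $I$ be the segment from $x$ to $x'$. Choose $n$ so large that $T(\gamma,n)\subset B$ whenever $F(\gamma)\in I$. The set $Y$ is the union of the finitely many compact sets
$$Y_v=\{F(\gamma):\gamma\in\mathcal R,\ \gamma_n=v\}.$$
Any two points $y=F(\gamma)$ and $y'=F(\gamma')$ of $Y_v\cap I$, with $\gamma_n=\gamma'_n=v$, are joined in $B$ by the connected set
$$\{y,y'\}\cup T(\gamma,n)\cup T(\gamma',n).$$
This detour meets $Y$ only in $y$ and $y'$.

Walk along $I$ from $x$. If no point of $Y$ lies strictly ahead, go on to $x'$. Otherwise advance to the infimum $y$ of the points of $Y$ strictly ahead. Since there are finitely many $Y_v$, one of them contains both $y$ and a point that was strictly ahead. Take a detour from $y$ to the last point of $Y_v\cap I$, and repeat. No $v$ is used twice, which proves the claim.

*Step 4: conclusion.* Let $J$ be the union of the sets $J(B,x,x')$, with $B$ in a countable basis and $x,x'$ in a countable dense set. By Step 2, $F^{-1}(J)$ is countable.

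Suppose a compact set $X\subset Z$ of dimension at least $d-1$ misses $F^{-1}(J)$. The set $S=F(X)$ has dimension at least $d-1$ by Hurewicz's theorem. It has empty interior, so its dimension is exactly $d-1$. By (∗), it separates two points $x,x'$ of the dense set within some basis ball $B$. By Step 3, $S$ meets $J(B,x,x')$, a contradiction. $\square$

**Proof of Corollary 5:** Rough isometries preserve hyperbolicity and induce bi-Hölder maps of boundaries. So it suffices to show that every set $\Xi\subset\partial G$ of Hausdorff dimension $0$ is avoided by a compact set of dimension at least $d-1$.

(a) Assume $\varepsilon<1$. Let $Z=[1/4,3/4]^{d-1}\times\mathcal C$, where $\mathcal C\subset(0,1)$ is a self-similar Cantor set of dimension $\varepsilon$, and let $G=G(Z)$. Lemma 7(b) gives $p(G)\le d-1+\varepsilon$. The projection of $\Xi$ to $\mathcal C$ has dimension $0$, so it omits a point $t$. The cube $[1/4,3/4]^{d-1}\times\{t\}$ avoids $\Xi$.

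(b) The boundary is the limit set $Z=S^d\setminus\bigcup_iB_i$. Here the $B_i$ are open round balls, and for some $c>0$
$$\operatorname{dist}(B_i,B_j)\ge c\min(\operatorname{diam}B_i,\operatorname{diam}B_j)\qquad(i\ne j).$$
The set $Z$ is porous, so Lemma 7(b) and (2) give $p(G)<d$.

On $S^d$ define
$$\delta(x,y)=\min\Big(|x-y|,\ \inf_i\big(\operatorname{dist}(x,B_i)+\operatorname{dist}(y,B_i)\big)\Big).$$
If a point is within $t$ of two of the balls, then the smaller ball has diameter at most $2t/c$. It follows that $\delta(x,z)\le C(c)\max(\delta(x,y),\delta(y,z))$. By the usual chain construction [He, Proposition 14.5], some positive power of $\delta$ is comparable to a pseudometric.

Let $h$ be the distance from the center of $B_1$ in this pseudometric. Then $h$ is Hölder continuous, is constant on each $B_i$, and is positive on $B_2$. The set $h(\Xi)\cup\bigcup_ih(B_i)$ has dimension $0$, so it omits an interior point $t$ of the range of $h$. The compact set $h^{-1}(t)$ lies in $Z\setminus\Xi$. It separates $S^d$, so its dimension is at least $d-1$. $\square$

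## 8. Balls in $\mathbb Z^{d+1}$

**Proof of Theorem 6:** The box $\{1,\dots,n\}^{d+1}$, $n\ge2$, has $\lambda_1\ge4/n^2$. If it packs in $\mathbb R^d$, then (3) gives
$$4n^{-2}\le4\pi^2(d+1)\,n^{-2-2/d},$$
that is, $n\le(\pi^2(d+1))^{d/2}$. A ball of radius $R$ contains such a box with $n\ge R/(d+1)$. This proves the upper bound.

For the lower bound we interleave translates of the cubic packing. Suppose $u\in\mathbb R^d$ satisfies
$$|u|=1,\qquad|u|_\infty\le1/3,\qquad\operatorname{dist}(ju,\mathbb Z^d)>1\quad(2\le j\le n).\tag{8}$$
The first two conditions give $|u+x|>1$ for every nonzero $x\in\mathbb Z^d$. So the balls of diameter $1$ centered at $x+ju$, for $x\in\mathbb Z^d$ and $0\le j\le n$, have contacts graph $\mathbb Z^d\times\{0,\dots,n\}$. Hence $R(d)\ge\lfloor n/2\rfloor$.

Put $m=d-9$, and choose $u_1,\dots,u_m$ independently and uniformly in $[0,m^{-1/2}]$. Take the last nine coordinates equal, so that $|u|=1$. For large $d$ we have $|u|_\infty\le1/3$.

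With probability tending to $1$, we have $\sum_{i\le m}u_i^2>1/4$. This gives (8) for $2\le j\le\sqrt m/2$.

For larger $j$, each $ju_i$ with $i\le m$ has density at most $2$ modulo $1$. So (8) fails for that $j$ with probability at most $2^m$ times the volume of the unit ball of $\mathbb R^m$. This is at most $(C/m)^{m/2}$. By a union bound, (8) can be achieved with $n=\lfloor\frac12(m/C)^{m/2}\rfloor$. $\square$

## 9. Further problems

Our results do not give an exact criterion in a fixed dimension. In particular, when $d-1\le p(G)\le d$, packing up to rough isometry is left undecided in general.

**Problem 1.** Is there an invariant that determines $\dim G$ up to a factor depending only on the degree? Inequality (3) suggests using the energy of maps to Hilbert space.

**Problem 2.** Suppose a hyperbolic group has $p(G)<d$, and its boundary has topological dimension at most $d-2$. Is it roughly isometric to a graph that packs in $\mathbb R^d$?

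**Problem 3.** Which graphs of unbounded degree pack in some $\mathbb R^d$? Theorem 1(a) holds without a degree bound.

## References

[AP] B. Awerbuch and D. Peleg. Sparse partitions. *Proc. 31st FOCS* (1990).

[BC] I. Benjamini and N. Curien. On limits of graphs sphere packed in Euclidean space and applications. *European J. Combin.* 32 (2011), 975–984.

[BS] I. Benjamini and O. Schramm. Lack of sphere packing of graphs via non-linear potential theory. arXiv:0910.3071.

[BLR] P. Biswal, J. R. Lee and S. Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. *J. ACM* 57 (2010).

[BoS] M. Bonk and O. Schramm. Embeddings of Gromov hyperbolic spaces. *Geom. Funct. Anal.* 10 (2000).

[BP] M. Bourdon and H. Pajot. Cohomologie $\ell_p$ et espaces de Besov. *J. Reine Angew. Math.* 558 (2003).

[CKR] G. Călinescu, H. Karloff and Y. Rabani. Approximation algorithms for the 0-extension problem. *SIAM J. Comput.* 34 (2005).

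[Ch] H. Chen. Apollonian ball packings and stacked polytopes. arXiv:1306.2515.

[Dr] A. N. Dranishnikov. Cohomological dimension theory of compact metric spaces. *Topology Atlas Invited Contributions* 6 (2001).

[DGLTU] Z. Dvořák, D. Gonçalves, A. Lahiri, J. Tan and T. Ueckerdt. On comparable box dimension. arXiv:2203.07686.

[FM] P. Frankl and H. Maehara. On the contact dimensions of graphs. *Discrete Comput. Geom.* 3 (1988).

[He] J. Heinonen. *Lectures on Analysis on Metric Spaces.* Springer, 2001.

[HK] P. Hliněný and J. Kratochvíl. Representing graphs by disks and balls. *Discrete Math.* 229 (2001).

[HM] D. Hume and J. M. Mackay. Connecting conformal dimension and Poincaré profiles. arXiv:2511.10469.

[HW] W. Hurewicz and H. Wallman. *Dimension Theory.* Princeton University Press, 1941.

[KLPT] J. Kelner, J. R. Lee, G. Price and S.-H. Teng. Metric uniformization and spectral bounds for graphs. *Geom. Funct. Anal.* 21 (2011).

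[Ko] P. Koebe. Kontaktprobleme der konformen Abbildung. *Ber. Sächs. Akad. Wiss. Leipzig* 88 (1936).

[Kor] N. Korevaar. Upper bounds for eigenvalues of conformal metrics. *J. Differential Geom.* 37 (1993).

[KL] R. Krauthgamer and J. R. Lee. The intrinsic dimensionality of graphs. *Combinatorica* 27 (2007).

[KLMN] R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor. Measured descent: a new embedding method for finite metrics. *Geom. Funct. Anal.* 15 (2005).

[L1] J. R. Lee. Separators in region intersection graphs. arXiv:1608.01612.

[L2] J. R. Lee. Discrete uniformizing metrics on distributional limits of sphere packings. arXiv:1701.07227.

[MTTV] G. Miller, S.-H. Teng, W. Thurston and S. Vavasis. Separators for sphere-packings and nearest neighbor graphs. *J. ACM* 44 (1997).

[P] P. Pansu. Large scale conformal maps. arXiv:1604.01195.

[ST] D. Spielman and S.-H. Teng. Spectral partitioning works: planar graphs and finite element meshes. *Linear Algebra Appl.* 421 (2007).
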